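\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{alphtheorem}{Theorem}
\renewcommand{\thealphtheorem}{\Alph{alphtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbf A}
\newcommand{\Gm}{\mathbb G_m}
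\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}

\title[Strong approximation without a group action]{Strong approximation without a group action: homogeneous spaces, anisotropic tori, and affine cubic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth variety over a number field with a dense open subset $G/H$, where $G$ and $H$ are connected linear groups. Without assuming that the action extends to $X$, we prove that $X$ satisfies strong approximation off some finite set of places if and only if it is simply connected. For anisotropic tori split by real abelian fields the method works over $\Z$. This gives affine cubic surfaces of log K3 type whose integer points are governed by the Brauer--Manin obstruction.
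\end{abstract}

\maketitle

\section{Introduction}

We study integral points on partial compactifications of homogeneous spaces. Let $K$ be a number field. A \emph{variety} is a geometrically integral separated $K$-scheme $X$ of finite type. It is \emph{simply connected} if $\overline X=X_{\overline K}$ has no nontrivial connected finite \'etale cover. The letter $S$ always denotes a finite set of places containing the archimedean ones. We write $\Ad$ for the adeles of $K$ and $\Ad^S$ for the adeles outside $S$.

\begin{definition}
A variety $X$ satisfies \emph{strong approximation off $S$} if $X(K)$ is dense in $X(\Ad^S)$. It satisfies \emph{strong approximation with Brauer--Manin obstruction off $S$} if the closure of $X(K)$ in $X(\Ad^S)$ contains the projection of the set $X(\Ad)^{\Br}$ of adelic points orthogonal to $\Br X$.
\end{definition}

The second property implies that the Brauer--Manin obstruction is the only obstruction to the existence of an $\OO_S$-point on any model of $X$. We prove the following three results. In none of them is a group assumed to act on $X$.

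\begin{alphtheorem}[Corollary \ref{cor:A}]\label{thmA}
Let $G$ be a connected linear algebraic group over $K$ and let $H\subseteq G$ be a connected closed subgroup. There is a finite set of places $S_0$ such that the following hold for every smooth variety $X$ containing $G/H$ as a dense open subset.
\begin{enumerate}
\item If $X$ is simply connected, then it satisfies strong approximation with Brauer--Manin obstruction off every $S\supseteq S_0$.
\item $X$ satisfies strong approximation off some $S$ if and only if it is simply connected.
\end{enumerate}
\end{alphtheorem}

\begin{alphtheorem}[Corollary \ref{cor:B}]\label{thmB}
Let $T$ be an anisotropic torus over $\Q$ which splits over a real abelian field. Every smooth simply connected variety over $\Q$ containing a $T$-torsor as a dense open subset satisfies strong approximation with Brauer--Manin obstruction off $\{\infty\}$.
\end{alphtheorem}

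\begin{alphtheorem}[Propositions \ref{prop:norm} and \ref{prop:sixer}]\label{thmC}
Let $L$ be a cyclic cubic field. The following affine cubic surfaces over $\Q$ satisfy strong approximation with Brauer--Manin obstruction off $\{\infty\}$.
\begin{enumerate}
\item The surface $\Nm_{L/\Q}(\xi)-\Tr_{L/\Q}(\beta\xi)=k$, where $\beta\in L^\times$, $k\in\Q$, and $k^2-4\Nm_{L/\Q}(\beta)$ is a nonzero square.
\item The surface $Y\setminus D$, where $Y$ is a smooth cubic surface with a Galois-stable set of six disjoint lines, and $D$ is a plane section made of three conjugate non-concurrent lines defined over $L$.
\end{enumerate}
\end{alphtheorem}

\subsection{Motivation: a converse to Minchev's theorem}

Minchev \cite{Min} showed that a normal variety with a rational point which satisfies strong approximation off some $S$ is simply connected. For semisimple groups the converse is the theorem of Kneser and Platonov \cite[Theorem~7.12]{PR}. The Brauer--Manin obstruction was brought into the subject by Colliot-Th\'el\`ene and Xu \cite{CTX09}. It was shown to be the only obstruction for tori by Harari \cite{Har08}, and for homogeneous spaces with connected stabilizers by Borovoi and Demarche \cite{BD}.

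Strong approximation is not a birational invariant, so these results do not pass formally from a homogeneous space $U$ to a variety $X\supseteq U$. When $\Br U/\Br X$ is finite, Harari's formal lemma does the job \cite{CTX13}, but this group is infinite already for $\Gm\subset\mathbb A^1$. Cao and Xu treated toric varieties \cite{CXtoric} and equivariant partial compactifications of groups \cite{CXgroupic}, and Cao \cite{Cao} treated those of homogeneous spaces. See \cite{WXZ} for a recent refinement in the toric case. All of these works use the action on the boundary, and they leave open the following question.

\begin{question}\label{q:main}
Let $X$ be a smooth simply connected variety containing a dense open subset $G/H$, with $G$ and $H$ connected and linear. Does $X$ satisfy strong approximation off some $S$ if the action does not extend to $X$?
\end{question}

Theorem~\ref{thmA} answers it positively, over the ground field. Dropping equivariance enlarges the class considerably, since one may now blow up arbitrary centres in the boundary any number of times. It also makes a condition on $S$ necessary, even for tori. Indeed, the smooth simply connected surface $xyz=x+y+1$ contains $\Gm^2$, but its integer points are not Zariski-dense.

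\subsection{Motivation: integer points on log K3 surfaces}

The surfaces in Theorem~\ref{thmC} are simply connected complements of anticanonical divisors, that is, log K3 surfaces. The integral Brauer--Manin obstruction on such surfaces was studied by Colliot-Th\'el\`ene and Wittenberg \cite{CTW} for sums of three cubes. Harpaz \cite{Hp19} gave sufficient conditions for the existence of $S$-integral points on certain log K3 surfaces fibred in conics. Over $\Z$, much of what is known is negative. The Brauer--Manin obstruction is insufficient for the surfaces of \cite{Hp17} and for Markoff surfaces \cite{LM,CTWX}, and the integer points of a simply connected affine cubic surface can be dense and thin \cite{CZ}. We do not know an earlier example of an affine log K3 surface for which the closure of the integer points was shown to be the Brauer--Manin set.

Our method needs a dense torus with many units. It therefore does not apply to sums of three cubes or to the Markoff surfaces over $\Z$. For nonabelian totally real splitting fields, it gives Theorem~\ref{thmB} only under Leopoldt's conjecture.

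\section{Tori and homogeneous spaces}

This section collects what we need about Brauer groups and units. Let $T$ be a torus over $K$, with geometric character and cocharacter lattices $M$ and $N$. Put $\Gamma_K=\Gal(\overline K/K)$ and $\Br_1X=\ker(\Br X\to\Br\overline X)$.

\subsection{The Brauer group of a torus}

Since $\Pic\overline T=0$, there is a Galois-equivariant isomorphism
\begin{equation}\label{eq:br}
\Br\overline T=H^2(\overline T,\Q/\Z(1))\cong\Hom_{\mathrm{cont}}\bigl(\textstyle\bigwedge^2N\otimes\widehat\Z(1),\Q/\Z\bigr).
\end{equation}
Let $\chi,\chi'\in M$ and let $\zeta$ be a primitive $c$-th root of unity. The symbol algebra $(\chi,\chi')_\zeta$ corresponds to the homomorphism on $\bigwedge^2N\otimes\mu_c$ which sends $n\wedge n'\otimes\zeta$ to $(\chi(n)\chi'(n')-\chi(n')\chi'(n))/c$.

The surjectivity in the next lemma is due to Demeio \cite{Dem}. We include a proof.

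\begin{lemma}\label{lem:lift}
The group $(\Br\overline T)^{\Gamma_K}$ is finite, and $\Br T$ surjects onto it.
\end{lemma}
\begin{proof}
By \eqref{eq:br}, the group is killed by the number of roots of unity in a splitting field of $T$, so it is finite. By the Hochschild--Serre spectral sequence, the obstruction to lifting an invariant class lies in $H^3(K,\overline K^\times\oplus M)=H^3(K,M)$.

This group injects into the product of the $H^3(K_v,M)$ over the real places. To see this, let $M'$ be the kernel of the natural surjection onto $M$ from the module induced from $K(\sqrt{-1})$. That field has strict cohomological dimension $2$. Hence $H^3(K,M)$ injects into $H^4(K,M')=H^3(K,M'\otimes\Q/\Z)$, and the latter is the product of its real localizations by Poitou--Tate.

It thus suffices to prove surjectivity over $\R$. There $T$ is a product of tori $T_i$, each of which is one-dimensional or equal to $R_{\CC/\R}\Gm$. So $\bigwedge^2N$ is the sum of the $\bigwedge^2N_i$ and the $N_i\otimes N_j$ with $i<j$. An invariant class of order $c$ supported on $N_i\otimes N_j$ is an equivariant pairing $T_i[c]\times T_j[c]\to\mu_c$. Up to sign, it lifts to the cup product of the torsors given by multiplication by $c$ on $T_i$ and $T_j$. Finally, $\bigwedge^2N_i\ne0$ only for $T_i=R_{\CC/\R}\Gm$, and then the obstruction group $H^3(\R,\CC^\times\oplus M_i)$ vanishes.
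\end{proof}

Let $F$ be a number field splitting $T$, with exactly $w$ roots of unity, and let $\fp\nmid w$ be a prime of $F$. A point of $T(F_\fp)=N\otimes F_\fp^\times$ has a valuation in $N$. A point $u\in T(\OO_\fp)$ has a $w$-th power residue symbol $\leg u\fp\in N\otimes\mu_w$. We write the group $N\otimes\mu_w$ additively.

\begin{lemma}\label{lem:tame}
Let $\alpha\in\Br T$ have image $\omega$ in \eqref{eq:br}. If $F$ contains a sufficiently large number field, then $\omega$ factors through $\bigwedge^2N\otimes\mu_w$, and
\[ \inv_\fp\alpha(xu)-\inv_\fp\alpha(x)=\pm\,\omega\Bigl(n\wedge\leg u\fp\Bigr) \]
for all $\fp\nmid w$, all $x\in T(F_\fp)$ of valuation $n$, and all $u\in T(\OO_\fp)$. The sign depends only on conventions.
\end{lemma}
\begin{proof}
Over $\overline K$, hence over some number field, $\alpha$ is a sum of symbol algebras. For a symbol algebra, the claim is the formula for the tame Hilbert symbol.
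\end{proof}

\subsection{Standard homogeneous spaces}

For a connected linear group $G$, let $G^{\mathrm{tor}}$ be its maximal toric quotient, and let $G^{\mathrm{ss}}$ be the derived group of its maximal reductive quotient.

\begin{definition}
Let $H\subseteq G$ be connected linear groups. We call $U=G/H$ \emph{standard} if $G^{\mathrm{ss}}$ is simply connected and $H^{\mathrm{tor}}\to G^{\mathrm{tor}}$ is injective. We then put $T=G^{\mathrm{tor}}/H^{\mathrm{tor}}$ and let $f\colon U\to T$ be the natural map.
\end{definition}

A torus is standard, with $f$ the identity.

\begin{lemma}\label{lem:standard}
Let $U$ be standard. Then $f$ is smooth and surjective with geometrically integral fibres, $\Pic\overline U=0$, and $\Br_1U=f^*\Br_1T$. Moreover, $(\Br\overline U)^{\Gamma_K}$ is finite.
\end{lemma}
\begin{proof}
The geometric fibres of the equivariant map $f$ are isomorphic to $\Phi=G_1/H_1$, where $G_1=\ker(G\to G^{\mathrm{tor}})$ and $H_1=\ker(H\to H^{\mathrm{tor}})$. We have $\Pic\overline G=0$, and every character of $\overline H$ extends to $\overline G$. So the exact sequence of \cite[Proposition~6.10]{San} gives $\Pic\overline U=0$ and $\overline K[U]^\times=\overline K[T]^\times$. Hence $\Br_1U=H^2(K,\overline K[T]^\times)=\Br_1T$.

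The manifold $\Phi(\CC)$ is simply connected, and its second homotopy group $\pi_1(H_1(\CC))$ is finite. The spectral sequence of the fibre bundle $f$, with coefficients in $\Q/\Z$, therefore shows that $\Br\overline T\to\Br\overline U$ is injective with finite cokernel. Now apply Lemma~\ref{lem:lift}.
\end{proof}

\begin{lemma}\label{lem:index}
Let $U$ be standard, let $B\subset\Br U$ be a finite subgroup, and let $x\in U(K_v)$. There is an open subgroup $V\subseteq T(K_v)$ of finite index such that every point of $f(x)V$ lifts to a point of $U(K_v)$ at which $B$ takes the same values as at $x$.
\end{lemma}
\begin{proof}
Let $T'\subseteq G$ be a maximal torus and put $c=|B|$. Let $\alpha\in\Br T'_{K_v}$ be the pullback of an element of $B$ along $t\mapsto tx$. By \eqref{eq:br}, the class $[c]^*\alpha-\alpha(1)$ is algebraic. It vanishes at $1$, so evaluating it defines a homomorphism on $T'(K_v)$, and this homomorphism is killed by $c$. Thus $\alpha(t^{c^2})=\alpha(1)$ for all $t\in T'(K_v)$. Let $V$ be the image of $T'(K_v)^{c^2}$. It is open of finite index because $T'\to T$ has a section up to isogeny.
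\end{proof}

Now let $X$ be a smooth variety containing a standard $U$ as a dense open subset. A prime divisor $E$ of $\overline X$ disjoint from $\overline U$ defines $n_E\in N$ by the rule $\chi(n_E)=\ord_E(\chi\circ f)$ for $\chi\in M$.

\begin{lemma}\label{lem:generate}
If $X$ is simply connected, then the $n_E$ generate $N$, and $\Br X/\Br K$ is finite.
\end{lemma}
\begin{proof}
If the $n_E$ do not generate $N$, there are a prime $\ell$ and $\chi\in M\setminus\ell M$ such that the divisor of $\chi\circ f$ on $\overline X$ is divisible by $\ell$. This function is not an $\ell$-th power, since $f$ has geometrically integral fibres. Its $\ell$-th root then defines a nontrivial \'etale cover, a contradiction.

The group $\Pic\overline X$ is generated by the $E$. Since $X$ is simply connected, this group is torsion-free and $\overline K[X]^\times=\overline K^\times$. So $\Br_1X/\Br K\subseteq H^1(K,\Pic\overline X)$ is finite. The group $\Br X/\Br_1X$ embeds in $(\Br\overline U)^{\Gamma_K}$, which is finite as well.
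\end{proof}

\subsection{Units}

Let $T(\OO_S)$ be the group of points of $T(K)$ which lie in the maximal compact subgroup of $T(K_v)$ for every $v\notin S$.

\begin{definition}\label{def:units}
The torus $T$ has \emph{enough $S$-units} if there is a finite extension $F_0/K$ with the following property. For all but finitely many primes $\fq$ of $K$ whose residue characteristic splits completely in $F_0$, the closure of $T(\OO_S)$ in $T(K_\fq)$ is open.
\end{definition}

\begin{lemma}\label{lem:units}
\leavevmode
\begin{enumerate}
\item Every torus has enough $S$-units for all $S$ containing a suitable finite set.
\item An anisotropic torus over $\Q$ split by a real abelian field has enough $\{\infty\}$-units.
\end{enumerate}
\end{lemma}
\begin{proof}
The property passes to products and quotients. For (1), we may thus assume that $T=R_{L/K}\Gm$ with $L/K$ Galois of degree $a$. Choose generators $\epsilon_j$ of $a^2$ principal primes of $L$ lying over distinct primes of $K$ that split completely in $L$, and put those primes in $S$. The $a^3$ conjugates $g\epsilon_j$ are multiplicatively independent. Waldschmidt \cite{Wal} proved that an $a\times b$ matrix of $\Q$-linearly independent $q$-adic logarithms of algebraic numbers has rank at least $ab/(a+b)$. For $b=a^2$ this exceeds $a-1$. So the $\epsilon_j$ topologically generate an open subgroup of $T(K_\fq)=(\Q_q^\times)^a$ whenever $q$ is large and splits completely in $L$.

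For (2), we may assume that $T$ is the norm one torus of a real abelian field $L$. The claim is then Leopoldt's conjecture for $L$, which was proved by Brumer \cite{Bru}.
\end{proof}

\section{Auxiliary primes}

We will correct a rational point of $T$ by letting it meet the boundary of $X$ at a few auxiliary primes. Without equivariance, the corrected point is integral at such a prime only if it satisfies a congruence there, and this congruence involves all the other auxiliary primes. In this section we find primes for which these congruences can be solved together.

Prescribing residue symbols between auxiliary primes goes back to Scholz, Reichardt and Shafarevich. When $T$ is not split, one also meets the symbols between a prime and its own conjugates, the \emph{spins} of \cite{FIMR}. We only fix these by the pigeonhole principle, in the spirit of \cite{KLR}. The congruences that residue symbols do not see call for a property of primitive root type, as in work on the bounded generation of $\mathrm{SL}_2$ \cite{CW,Vse}. We obtain it from the large sieve, using Linnik's device of raising a character sum to a high power.

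\subsection{Statement}

Let $F$ be a number field with exactly $w$ roots of unity. Call $a\in\widehat\OO_F^\times$ \emph{generic} if $\Nm_{F/\Q}(a)-1\in w\widehat\Z^\times$.

\begin{lemma}\label{lem:field}
Every number field lies in a Galois extension $F/\Q$ with the following properties. We have $12\mid w$, and $F$ is unramified outside $w$. Every $c\in\widehat\OO_F^\times$ whose components above $w$ are $1$ is a product of two generic elements.
\end{lemma}
\begin{proof}
Start with a Galois field $F_0$ and put $D=12\,|\mathrm{disc}\,F_0|$. For $\ell\mid D$, the $\ell$-adic cyclotomic character has open image on the inertia groups of $F_0$ above $\ell$. Choose a positive power $w$ of $D$ such that these images contain $1+w\Z_\ell$, and put $F=F_0(\mu_w)$. The corresponding images for $F$ are exactly $1+w\Z_\ell$. So $F$ has exactly $w$ roots of unity. By local class field theory, the norm maps $(\OO_F\otimes\Z_\ell)^\times$ onto $1+w\Z_\ell$ if $\ell\mid w$, and onto $\Z_\ell^\times$ otherwise.

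For $\ell\mid w$, choose $a_\ell$ of norm $1+w$. For $\ell\nmid w$, choose $a_\ell$ whose norm is congruent neither to $1$ nor to $\Nm(c_\ell)$ modulo $\ell$. This is possible as $\ell\geq5$. Then $a$ and $c/a$ are generic.
\end{proof}

Fix such a field $F$ which contains $K$ and splits $T$. It is totally complex. Put $d=[F:\Q]$ and $\Gamma=\Gal(F/K)$. For $n\in N$ and $c\in F^\times$, put
\[ \langle n,c\rangle=\prod_{g\in\Gamma}(gn)(gc)\in T(K). \]
We use the same notation for $c\in(F\otimes_KK_v)^\times$.

Let $a$ be generic, let $m$ be a multiple of $w^3$, and let $Y$ be large. Consider the prime ideals of $F$ whose norm is a prime $q\in(Y,2Y]$ and which have a generator $\varpi\equiv a\pmod m$. By the unit theorem, we can choose for each of them one such $\varpi$ all of whose conjugates are $O_m(Y^{1/d})$. Let $\cP(a,m,Y)$ be the set of chosen generators. By Chebotarev's theorem it has $\asymp_mY/\log Y$ elements.

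For such a $\varpi$, the prime $q$ splits completely in $F$, and $q\equiv\Nm(a)\pmod m$. Hence
\[ h(\varpi):=q(q-1)/w \]
is an integer prime to $m$. The completion of $F$ at $\varpi$ is $\Q_q$. We have $\Z_q^\times=\mu_w\times Z_\varpi$, where $Z_\varpi$ is procyclic and its order involves exactly the primes dividing $h(\varpi)$. The residue symbol kills $Z_\varpi$ and is bijective on $\mu_w$.

Now fix a list $n_1,\dots,n_r$ of generators of $N$ in which every entry occurs at least twice. Fix also generic elements $a_1,\dots,a_r$ and points $y_1,\dots,y_r\in T(F)$. Put $\cP_s=\cP(a_s,m,Y)$. For a tuple $(\varpi_s)\in\prod\cP_s$ with distinct norms $q_s$, put $Z_s=Z_{\varpi_s}$ and
\[ \tau_{st}=\langle n_t,\varpi_t\rangle\quad(t\neq s),\qquad \tau_{ss}=\langle n_s,\varpi_s\rangle/n_s(\varpi_s). \]
We view $\tau_{st}$ in the completion at $\varpi_s$, where it lies in $T(\Z_{q_s})=(N\otimes\mu_w)\times(N\otimes Z_s)$.

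\begin{definition}
The \emph{defect} of the tuple is the element $(\delta_s)$ of $(N\otimes\mu_w)^r$ given by
\[ \delta_s=\leg{y_s\prod_t\tau_{st}}{\varpi_s}. \]
The tuple is \emph{good} if the $h(\varpi_s)$ are pairwise coprime and, for each $s$, the projections of the $\tau_{st}$ with $t\ne s$ topologically generate $N\otimes Z_s$.
\end{definition}

\begin{proposition}\label{prop:primes}
For every $m_0\geq1$ there is a multiple $m$ of $m_0w^3$ such that the following holds for all large $Y$. Suppose that the defect of every good tuple satisfies
\begin{equation}\label{eq:orth}
\sum_s\omega(n_s\wedge\delta_s)=0\quad\text{for all $\Gamma$-invariant }\omega\colon\textstyle\bigwedge^2N\otimes\mu_w\to\Q/\Z.
\end{equation}
Then there is a good tuple with $\delta_s\in n_s\otimes\mu_w$ for all $s$.
\end{proposition}

\subsection{Consequences of the large sieve}

Put $\kappa=1/(16d)$. Implied constants may depend on $m$ and on the data fixed above. Characters are extended by zero to non-units.

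\begin{lemma}\label{lem:sieve}
Let $\beta\colon\cP_t\to\CC$ satisfy $|\beta|\leq1$. For all but $O(Y^{1/2})$ primes $q\in(Y,2Y]$, every nontrivial character $\chi$ of $(\OO_F/q^2)^\times$ satisfies
\[ \Bigl|\sum_{\varpi\in\cP_t}\beta(\varpi)\chi(\varpi)\Bigr|\leq Y^{1-\kappa}. \]
The implied constant does not depend on $\beta$.
\end{lemma}
\begin{proof}
Replacing $\chi$ by the associated primitive character changes at most $d$ terms. So let $\chi$ be primitive, call the sum $A(\chi)$, and put $b=4d$. Then $A(\chi)^b=\sum c_\xi\chi(\xi)$, where $\xi$ runs through a box of side $O(Y^4)$ in $\OO_F\cong\Z^d$. Unique factorization of ideals gives $\sum|c_\xi|^2\leq b!\,|\cP_t|^b\ll Y^b$.

By the usual argument with Gauss sums, the sum of $|\sum c_\xi\chi(\xi)|^2$ over the multiplicative characters of conductor $\mathfrak f$ is at most the same sum over the additive characters of conductor $\mathfrak f$. Let $\mathfrak f\neq(1)$ run through the divisors of the various $q^2$. The additive characters that occur are distinct points of $(\R/\Z)^d$, at mutual distance at least $(2Y)^{-4}$. The large sieve inequality in $d$ dimensions \cite{Hux} gives
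\[ \sum_\chi|A(\chi)|^{2b}\ll(Y^4)^d\sum|c_\xi|^2\ll Y^{2b}. \]
So $|A(\chi)|>\frac12Y^{1-\kappa}$ for only $O(Y^{2b\kappa})=O(Y^{1/2})$ characters.
\end{proof}

\begin{lemma}\label{lem:symbols}
Fix $c>0$, and let $\cP_s'\subseteq\cP_s$ satisfy $|\cP_s'|\geq c|\cP_s|$. As $Y\to\infty$, the symbols
\[ \lambda_{s,t,g}=\leg{g\varpi_t}{\varpi_s}\in\mu_w\qquad(s<t,\ g\in\Gamma) \]
become jointly equidistributed on $\prod\cP_s'$.
\end{lemma}
\begin{proof}
Tuples with a repeated norm are negligible. Take a nontrivial character of the product of these copies of $\mu_w$, and choose $s<t$ such that it is nontrivial on some factor $(s,t,g)$. After fixing all variables except $\varpi_s$ and $\varpi_t$, the character sum takes the form
\[ \sum_{\varpi_s}\beta'(\varpi_s)\sum_{\varpi_t}\beta(\varpi_t)\chi_{\varpi_s}(\varpi_t),\qquad|\beta|,|\beta'|\leq1. \]
Here $\chi_{\varpi_s}$ is a character of $(\OO_F/q_s)^\times$. It is nontrivial because the primes $(g^{-1}\varpi_s)$ are distinct. By Lemma~\ref{lem:sieve}, the sum is $O(Y^{2-\kappa})=o(|\cP_s'||\cP_t'|)$.
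\end{proof}

\begin{lemma}\label{lem:good}
Put $\eta_m=\sum_{\ell\nmid m}(\ell-1)^{-2}$, the sum being over primes. As $Y\to\infty$, the proportion of tuples in $\prod\cP_s$ that are not good is at most $(r^2+r\dim T)\eta_m+o(1)$.
\end{lemma}
\begin{proof}
Choose the $\varpi_s$ independently and uniformly. Let $p_s(\ell)$ be the probability that $\ell\mid h(\varpi_s)$. It vanishes for $\ell\mid m$. For fixed $\ell\nmid m$ it tends to $1/(\ell-1)$ by Chebotarev's theorem, because $F(\mu_\ell)/F$ has degree $\ell-1$ and is totally ramified above $\ell$. The Brun--Titchmarsh inequality gives $p_s(\ell)\ll1/\ell$ for $\ell\leq\sqrt Y$, and trivially $p_s(\ell)\ll(\log Y)/\ell$ for all $\ell$. Therefore
\begin{equation}\label{eq:eta}
\sum_\ell p_s(\ell)p_t(\ell)\leq\eta_m+o(1),\qquad\sum_\ell p_s(\ell)/\ell\leq\eta_m+o(1).
\end{equation}
By the first bound, coprimality fails with probability at most $r^2\eta_m+o(1)$.

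Next fix $s$ and $\varpi_s$. At the cost of $o(1)$, we may assume that $q_s$ is not exceptional in Lemma~\ref{lem:sieve} for $\beta=1$ and any $t$. Let $\ell\mid h(\varpi_s)$, and let $\rho\colon\Z_{q_s}^\times\to\mathbb F_\ell$ be a surjective homomorphism. It factors through $(\Z/q_s^2)^\times$. For $t\ne s$, the image of $\tau_{st}$ in $N/\ell N$ is $\sum_g\rho(g\varpi_t)\,gn_t$. A nonzero linear form in the $\rho(g\varpi_t)$, $g\in\Gamma$, is the value at $\varpi_t$ of a surjective homomorphism $(\OO_F/q_s^2)^\times\to\mathbb F_\ell$. So it vanishes with probability at most $1/\ell+O(Y^{-\kappa}\log Y)$.

Choose a basis of $N/\ell N$ among the $n_t$ with $t\neq s$, and replace its members one at a time by the images of the corresponding $\tau_{st}$. At each step we keep a basis unless one linear form as above vanishes. This form depends only on the previous steps, and its coefficient at $g=1$ is nonzero. Now sum over the $O(\log Y)$ primes $\ell\mid h(\varpi_s)$. We find that generation of $N\otimes Z_s$ fails with probability at most $\dim T\cdot\sum_{\ell\mid h(\varpi_s)}1/\ell+o(1)$. Averaging over $\varpi_s$ and using the second bound in \eqref{eq:eta} finishes the proof.
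\end{proof}

\subsection{Removing the defect}

For $s\neq t$, $g\in\Gamma$ and $\zeta\in\mu_w$, consider the element of $(N\otimes\mu_w)^r$ with $s$-th entry $gn_t\otimes\zeta$, with $t$-th entry $g^{-1}n_s\otimes g^{-1}\zeta$, and with all other entries zero. Let $\Delta$ be the subgroup generated by these elements. The data $(s,t,g,\zeta)$ and $(t,s,g^{-1},g^{-1}\zeta)$ give the same element, so those with $s<t$ suffice.

\begin{lemma}\label{lem:linalg}
An element of $(N\otimes\mu_w)^r$ which satisfies \eqref{eq:orth} lies in $\Delta+\bigoplus_sn_s\otimes\mu_w$.
\end{lemma}
\begin{proof}
Let $(\phi_s)$ be a character of $(N\otimes\mu_w)^r$ which kills this subgroup. By duality, it suffices to find an invariant $\omega$ with $\phi_s=\omega(n_s\wedge\,\cdot\,)$ for all $s$.

We have $\phi_s(n_s\otimes\zeta)=0$. Taking $g=1$ gives $\phi_s(n_t\otimes\zeta)=-\phi_t(n_s\otimes\zeta)$. So if $\sum c_sn_s=0$, then $\sum c_s\phi_s$ kills every $n_t\otimes\zeta$ and hence vanishes. Thus $n_s\mapsto\phi_s$ extends linearly to $N$. The resulting pairing is alternating, and so defines $\omega$. For general $g$ and $s\neq t$, the relation says that
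\[ \omega(n_s\wedge gn_t\otimes\zeta)=\omega\bigl(g^{-1}(n_s\wedge gn_t\otimes\zeta)\bigr). \]
Since every $n_s$ occurs twice in the list, these elements generate $\bigwedge^2N\otimes\mu_w$ for each fixed $g$. So $\omega$ is invariant.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:primes}]
Put $c=w^{-\dim T}$. Choose $m$ so divisible that $(r^2+r\dim T)\eta_m<c^rw^{-r^2|\Gamma|}$. The symbol $\leg{y_s\tau_{ss}}{\varpi_s}$ depends on $\varpi_s$ alone, so it is constant on a subset $\cP_s'\subseteq\cP_s$ of proportion at least $c$. By Lemma~\ref{lem:symbols}, each value of the family $(\lambda_{s,t,g})_{s<t}$ is taken on a subset of $\prod\cP'_s$ whose proportion in $\prod\cP_s$ is at least $c^rw^{-r^2|\Gamma|}-o(1)$. By Lemma~\ref{lem:good}, for large $Y$ each value is taken by a good tuple in $\prod\cP'_s$.

Since $w^3\mid m$, the Hilbert symbols above $w$ of conjugates of the $\varpi_s$ depend only on the $a_s$. The power reciprocity law therefore gives, for $s<t$,
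\[ \leg{g^{-1}\varpi_s}{\varpi_t}=g^{-1}\leg{\varpi_s}{g\varpi_t}=\zeta_{s,t,g}\cdot g^{-1}\lambda_{s,t,g}, \]
with $\zeta_{s,t,g}$ independent of the tuple. So on $\prod\cP_s'$ the defect is a constant plus the sum of the generators of $\Delta$ attached to the data $(s,t,g,\lambda_{s,t,g})$. Hence the defects of the good tuples in $\prod\cP_s'$ fill a coset of $\Delta$. By hypothesis and Lemma~\ref{lem:linalg}, this coset meets $\bigoplus_sn_s\otimes\mu_w$.
\end{proof}

\section{Strong approximation}

We now prove the theorem from which Theorems \ref{thmA} and \ref{thmB} follow. Besides the previous sections, the proof uses three known results.
\begin{itemize}
\item[(BD)] Let $U=G/H$ be standard, and suppose that $G^{\mathrm{ss}}$ satisfies strong approximation off $S$. Then $U$ satisfies strong approximation with Brauer--Manin obstruction off $S$. This is a case of the main theorem of \cite{BD}.
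\item[(TN)] Every continuous character of finite order of $T(\Ad)/T(K)$ is given by the Brauer--Manin pairing with a class in $H^2(K,M)\subseteq\Br_1T$. This is Tate--Nakayama duality; see \cite{Har08}.
\item[(H)] Let $U$ be a dense open subset of a smooth variety $X$ with model $\cX$, and let $\alpha\in\Br U\setminus\Br X$. For infinitely many $v$, the class $\alpha$ takes a nonzero value on $U(K_v)\cap\cX(\OO_v)$. This is due to Harari \cite{Har94}; see \cite[Theorem~13.4.1]{CTS}.
\end{itemize}

\begin{theorem}\label{thm:main}
Let $U=G/H$ be standard. Suppose that $G^{\mathrm{ss}}$ satisfies strong approximation off $S$ and that $T$ has enough $S$-units. Then every smooth simply connected variety $X$ containing $U$ as a dense open subset satisfies strong approximation with Brauer--Manin obstruction off $S$.
\end{theorem}

\begin{proof}
Let $(x_v)\in X(\Ad)^{\Br}$. Consider a neighbourhood
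\[ W=\prod_{v\in\Sigma\setminus S}W_v\times\prod_{v\notin\Sigma}\cX(\OO_v) \]
of its projection, where $\Sigma\supseteq S$ is finite and $\cX$ is a model of $X$. We may enlarge $\Sigma$ at will, putting $W_v=\cX(\OO_v)$ at the new places. We must find a rational point in $W$.

\medskip\noindent\emph{Step 1: arcs through the boundary.}
Lift each $\omega\in(\Br\overline T)^{\Gamma_K}$ to $\alpha_\omega\in\Br T$ by Lemma~\ref{lem:lift}. By Lemma~\ref{lem:standard}, there is a finite subgroup $B_0\subset\Br U$ which contains all the $f^*\alpha_\omega$ and satisfies
\begin{equation}\label{eq:B0}
\Br U=B_0+f^*\Br_1T.
\end{equation}

For each prime divisor $E$ of $\overline X$ disjoint from $\overline U$, choose a smooth locally closed curve $C_E\subseteq\overline X$ which meets $\overline X\setminus\overline U$ in a single point. We take this point general on $E$ and the intersection transversal. Let $z$ be a local parameter on $C_E$ there. The formal expansion of $f|_{C_E}$ is $n_E(z)b_E(z)$ with $b_E\in T(\overline K[[z]])$. By Tsen's theorem, $B_0$ restricts to zero on $C_E\cap\overline U$.

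Choose $F\supseteq K$ as in Lemma~\ref{lem:field}, so large that the following hold. All these data are defined over $F$, and $B_0$ vanishes on the curves already over $F$. The field $F$ splits $T$ and contains the field of Definition~\ref{def:units}. Finally, Lemma~\ref{lem:tame} applies to all the $\alpha_\omega$.

Spreading out, we see that for almost all primes $\fp$ of $F$ we have $b_E\in T(\OO_\fp[[z]])$, and $z$ identifies a residue disc of $C_E$ with $\fp\OO_\fp$. Each nonzero $\xi\in\fp\OO_\fp$ thus gives a point
\begin{equation}\label{eq:arc}
\gamma_E(\xi)\in U(F_\fp)\cap\cX(\OO_\fp),\qquad f(\gamma_E(\xi))=n_E(\xi)b_E(\xi),
\end{equation}
at which $B_0$ vanishes.

\medskip\noindent\emph{Step 2: the formal lemma.}
Enlarge $\Sigma$ so that it contains the places above $w$, and so that outside $\Sigma$ the following hold. The subset $U$ extends to an open $\cU\subseteq\cX$, and $B_0$ extends to $\cU$. Representatives of the finite group $\Br X/\Br K$ extend to $\cX$. The map $f$ sends $\cU(\OO_v)$ onto $T(\OO_v)$. The last condition can be met by Lemma~\ref{lem:standard}, the Lang--Weil estimates and Hensel's lemma. Move $x_v$ slightly into $U(K_v)$ for $v\in\Sigma$, and replace it by a point of $\cU(\OO_v)$ for $v\notin\Sigma$. The new point $(x_v)\in U(\Ad)$ is still orthogonal to $\Br X$.

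For $v\in\Sigma$, call a point of $U(K_v)$ \emph{acceptable} if $B_0$ takes the same values there as at $x_v$ and, when $v\notin S$, it lies in $W_v$. Choose an open subgroup $V_v\subseteq T(K_v)$ such that every point of $f(x_v)V_v$ has an acceptable lift. For $v\notin S$ this is possible because $f$ is smooth. For $v\in S$ we use Lemma~\ref{lem:index}, and take $V_v$ of finite index.

Put $V=\prod_{v\in\Sigma}V_v\times\prod_{v\notin\Sigma}T(\OO_v)$. The group $T(\Ad)/T(K)V$ is finite, by the finiteness of class numbers of tori. By (TN), there is a finite subgroup $B_1\subset\Br_1T$ such that every adelic point orthogonal to $B_1$ lies in $T(K)V$. Put $B=B_0+f^*B_1$.

A point of $U(K_v)\cap\cX(\OO_v)$ defines a character of $B$. Consider the characters that arise in this way for infinitely many $v$. By (H), their common kernel lies in $\Br X$. So every character of $B$ that kills $B\cap\Br X$ is a sum of them. We can therefore make $(x_v)$ orthogonal to $B$ by replacing $x_v$ with a point of $U(K_v)\cap\cX(\OO_v)$ for $v$ in a finite set $P$ disjoint from $\Sigma$. After doing so, we have $(f(x_v))\in yV$ for some $y\in T(K)$.

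For $v\in P$, the extension $F/K$ is unramified at $v$. Hence $f(x_v)/y\in T(\OO_v)$ is a norm from $T(\OO_F\otimes_{\OO_K}\OO_v)$. Since the $n_E$ generate $N$ by Lemma~\ref{lem:generate}, there are $c_E\in\widehat\OO_F^\times$, equal to $1$ away from $P$, such that $f(x_v)=y\prod_E\langle n_E,c_E\rangle$ in $T(K_v)$ for all $v\in P$. Write each $c_E$ as a product of two generic elements. Listing each $E$ twice, we obtain data $n_s,b_s,\gamma_s$ and generic elements $a_s$ for $1\leq s\leq r$.

Now add $P$ to $\Sigma$, and define acceptable points and $V_v$ at the new places as before. For $v\notin\Sigma$, call a point of $U(K_v)$ \emph{acceptable} if it lies in $\cX(\OO_v)$ and $B_0$ vanishes there. Then every point of $T(\OO_v)$ has an acceptable lift. We have arranged that $y\in T(\OO_v)$ for $v\notin\Sigma$, that
\begin{equation}\label{eq:sum}
\sum_{v\in\Sigma}\inv_v\alpha(x_v)=0\qquad(\alpha\in B_0),
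\end{equation}
and that $y\prod_s\langle n_s,a_s\rangle\in f(x_v)V_v$ for $v\in\Sigma$. Here we read $a_s$ as $1$ at the archimedean places.

\medskip\noindent\emph{Step 3: choosing the primes.}
Choose $m_0$ such that $\langle n_s,c\rangle\in V_v$ whenever $v\in\Sigma$ is finite and $c\in(\OO_F\otimes_{\OO_K}\OO_v)^\times$ is an $m_0$-th power or is congruent to $1$ modulo $m_0$. Let $m$ be given by Proposition~\ref{prop:primes} for the points $y_s=y/b_s(0)$. Let $Y$ be large and let $(\varpi_s)$ be a good tuple. Write $\fq_s$ for the prime of $K$ below $\varpi_s$, and identify $K_{\fq_s}$ with the completion of $F$ at $\varpi_s$. For integers $e_s\equiv1\pmod m$, put
\[ t(e)=y\prod_s\langle n_s,\varpi_s\rangle^{e_s}\in T(K). \]
We have $t(e)\in f(x_v)V_v$ for all $v\in\Sigma$. At the finite places this follows from the choice of $m_0$. At the archimedean places it follows from the connectedness of $(F\otimes_KK_v)^\times$. We also have $t(e)\in T(\OO_v)$ outside $\Sigma\cup\{\fq_1,\dots,\fq_r\}$. So $t(e)$ has an acceptable lift at every place other than the $\fq_s$. At $\fq_s$ we have
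\begin{equation}\label{eq:u}
t(e)=n_s(\varpi_s^{e_s})\,b_s(0)\,u_s(e),\qquad u_s(e)=y_s\prod_j\tau_{sj}^{e_j}\in T(\Z_{q_s}),
\end{equation}
and the residue symbol of $u_s(e)$ is $\delta_s$.

We claim that \eqref{eq:orth} holds. An invariant $\omega$ is an element of $(\Br\overline T)^{\Gamma_K}$. Apply global reciprocity to the value of $\alpha_\omega$ at $t_1=t(1,\dots,1)$. Since $f^*\alpha_\omega\in B_0$, the acceptable lifts and \eqref{eq:sum} give $\sum_s\inv_{\fq_s}\alpha_\omega(t_1)=0$. By \eqref{eq:arc} and \eqref{eq:u}, the point $t_1$ is the product of $f(\gamma_s(\varpi_s))$ and a unit with residue symbol $\delta_s$. The first factor has valuation $n_s$, and $\alpha_\omega$ vanishes there. So Lemma~\ref{lem:tame} gives $\inv_{\fq_s}\alpha_\omega(t_1)=\pm\omega(n_s\wedge\delta_s)$, with a sign independent of $s$. This proves the claim.

By Proposition~\ref{prop:primes}, we may now fix a good tuple with $\delta_s\in n_s\otimes\mu_w$ for all $s$. The component of $u_s(e)$ in $N\otimes\mu_w$ is then $n_s(\zeta_s)$ for some $\zeta_s\in\mu_w$ independent of $e$.

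\medskip\noindent\emph{Step 4: choosing the exponents.}
Let $\mathcal E$ be the subgroup of $T(\OO_S)$ of elements lying in $V_v$ for all $v\in\Sigma$. It has finite index, so its closure in each $T(\Z_{q_s})$ is open. These groups are virtually pro-$q_s$ for distinct primes $q_s$. Hence the closure of $\mathcal E$ in their product contains a product $\prod O_s$ of open subgroups.

As the tuple is good, the homomorphism
\[ \Z^r\to\prod_sN\otimes Z_s,\qquad(e'_j)\mapsto\Bigl(\prod_j\tau_{sj}^{me'_j}\Bigr)_s \]
has dense image. Indeed, its image is dense in each factor, because $m$ is prime to $h(\varpi_s)$, and the factors have pairwise coprime orders. So we can choose $e$ with $u_s(e)\in n_s(\zeta_s)O_s$ for all $s$. This remains true when we add a sufficiently divisible integer to all the $e_s$. We may thus take the $e_s$ so large that $\xi_s=\zeta_s\varpi_s^{e_s}$ satisfies $b_s(\xi_s)\in b_s(0)O_s$. Comparing \eqref{eq:arc} and \eqref{eq:u}, we obtain
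\[ f(\gamma_s(\xi_s))\in t(e)\,O_s\qquad(1\leq s\leq r). \]

\medskip\noindent\emph{Step 5: choosing a unit.}
The point $\gamma_s(\xi_s)$ is acceptable. Acceptability is an open condition, and $f$ is open on local points. Since the closure of $\mathcal E$ contains $\prod O_s$, there is $\epsilon\in\mathcal E$ such that $t=t(e)\epsilon$ has an acceptable lift at every $\fq_s$. By the definition of $\mathcal E$, it still has one at every other place, and almost all of these lifts can be taken in $\cU(\OO_v)$.

The resulting point of $U(\Ad)$ projects into $W$. It is orthogonal to $B_0$ by \eqref{eq:sum}. It is orthogonal to $f^*\Br_1T$ because it lies over $t\in T(K)$. By \eqref{eq:B0} and (BD), the set $W$ contains a point of $U(K)$.
\end{proof}

\begin{corollary}\label{cor:A}
Theorem~\ref{thmA} holds.
\end{corollary}
\begin{proof}
We first reduce to the standard case. There is a central extension of $G$ by a torus whose semisimple part is simply connected \cite[\S3]{CT08}. Replacing $G$ by this extension and $H$ by its preimage, we may assume that $G^{\mathrm{ss}}$ is simply connected. Next we use a construction of Borovoi \cite{Bor}. Embed $H^{\mathrm{tor}}$ in $Q=R_{A/K}\Gm$ for some \'etale $K$-algebra $A$, and embed $H$ diagonally in $G\times Q$. Then $U'=(G\times Q)/H$ is standard, and it is a $Q$-torsor over $U=G/H$.

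This torsor corresponds to a line bundle on $U_A$, which extends to the smooth scheme $X_A$. Its direct image is a vector bundle on $X$, whose total space $X'$ contains $U'$ as a dense open subset. If $X$ is simply connected, so is $X'$. The zero section and the projection show that both forms of strong approximation pass from $X'$ to $X$. As $U'$ does not depend on $X$, we may assume that $U$ is standard when proving them.

Let $S_0$ contain the archimedean places, the set from Lemma~\ref{lem:units}(1), and a place at which $G^{\mathrm{ss}}$ splits. Then (1) follows from Theorem~\ref{thm:main} and the theorem of Kneser and Platonov.

In (2), necessity is Minchev's theorem. Conversely, let $X$ be simply connected. Choose a finite subgroup $B\subset\Br X$ which generates $\Br X$ modulo constants and vanishes at the base point of $U$. Let $I_v$ be the set of characters of $B$ defined by points of $X(K_v)$. It contains $0$. Let $I$ be the set of characters lying in infinitely many $I_v$. Choose $S\supseteq S_0$ to contain all $v$ with $I_v\not\subseteq I$. For each $i\in I$, let it also contain $|B|$ places with $i\in I_v$, these sets of places being disjoint. The character defined by a point of $X(\Ad^S)$ lies in the group generated by $I$, so it can be cancelled at the places of $S$. Thus $X(\Ad)^{\Br}\to X(\Ad^S)$ is surjective, and (2) follows from (1).
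\end{proof}

\begin{corollary}\label{cor:B}
Let $T$ be a torus with enough $S$-units. Every smooth simply connected variety $X$ containing a $T$-torsor $U$ as a dense open subset satisfies strong approximation with Brauer--Manin obstruction off $S$. In particular, Theorem~\ref{thmB} holds.
\end{corollary}
\begin{proof}
We may assume that $X(\Ad)^{\Br}\neq\emptyset$. The same then holds for a smooth compactification of $X$. For compactifications of torsors under tori, the Brauer--Manin obstruction is the only obstruction to the existence of a rational point on the torsor \cite[Corollaire~8.7]{San}. So $U\cong T$, and Theorem~\ref{thm:main} applies. The last assertion follows from Lemma~\ref{lem:units}(2).
\end{proof}

\section{Affine cubic surfaces}

In this section $L$ is a cyclic cubic field and $T$ is its norm one torus. Since $L$ is real and abelian, Theorem~\ref{thmB} applies to $T$. To deduce Theorem~\ref{thmC}, it suffices to show that the surfaces in question are smooth and simply connected and contain a dense open $T$-torsor $U$. We use that $\pi_1(U(\CC))$ surjects onto the fundamental group of any smooth variety containing $U$ as a dense open subset.

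\begin{proposition}\label{prop:norm}
Let $\beta\in L^\times$ and $k\in\Q$, and suppose that $k^2-4\Nm(\beta)$ is a nonzero square. Then the surface $X\subset R_{L/\Q}\mathbb A^1$ given by $\Nm(\xi)-\Tr(\beta\xi)=k$ is smooth and simply connected, and contains a dense open $T$-torsor.
\end{proposition}
\begin{proof}
Let $\sigma$ generate $\Gal(L/\Q)$, and write $\xi_i=\sigma^i\xi$ for $i\in\Z/3$. Over $\CC$ the equation is $\xi_1\xi_2\xi_3-\sum\beta_i\xi_i=k$. It is irreducible, being linear in $\xi_3$ with coprime coefficients. At a singular point we would have $\xi_{i+1}\xi_{i+2}=\beta_i$ for all $i$. This gives $(\xi_1\xi_2\xi_3)^2=\Nm(\beta)$ and $k=-2\xi_1\xi_2\xi_3$, contrary to the hypothesis. So $X$ is smooth.

Choose $u\in\Q^\times$ with $u+\Nm(\beta)/u=k$, and let $U$ be the torsor $\Nm(\eta)=u$. Expanding the product shows that $\xi_i=\eta_i+\beta_{i+2}/\eta_{i+1}$ defines a morphism $\phi\colon U\to X$ over $\Q$.

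Choose $c_i\in\CC$ with $c_1c_2c_3=u$, and put $b_i=\beta_{i+2}/c_{i+1}$. The substitution $\eta_i=c_ix_{i-1}/x_i$ identifies $U_\CC$ with the subset $x_1x_2x_3\neq0$ of $\mathbb P^2$. In these coordinates, $\phi$ is given by the linear system
\[ \xi_ix_i-b_ix_{i+1}-c_ix_{i-1}=0\qquad(i\in\Z/3). \]
The determinant of this system is $\xi_1\xi_2\xi_3-\sum\beta_i\xi_i-k$, and the partial derivatives of the determinant are $2\times2$ minors. Since $X$ is smooth, the system has rank $2$ at every point of $X$. So $\phi$ is injective on complex points, and it is an open immersion by Zariski's main theorem.

For each $i$, consider the curve $x_i=z$, $x_{i+1}=c_i$, $x_{i-1}=-b_i$. On it, $\xi_i=0$ and the other two coordinates are polynomials in $z$. So the loop $|z|=1$ is contractible in $X(\CC)$. These three loops generate $\pi_1(U(\CC))$.
\end{proof}

\begin{proposition}\label{prop:sixer}
Let $Y$ and $D$ be as in Theorem~\ref{thmC}(2). Then $X=Y\setminus D$ is simply connected and contains a dense open $T$-torsor.
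\end{proposition}
\begin{proof}
None of the six lines lies in $D$, since the components of $D$ are conjugate and meet each other. So each of them meets $D$ transversally in one smooth point. By symmetry, each component of $D$ meets two of them. Contracting the six lines gives a Severi--Brauer surface. The components of $D$ become curves of self-intersection $1$, that is, three non-concurrent lines.

Their complement $U$ is an open subset of $X$ and is geometrically a torus. It is therefore a torsor under the torus with character lattice $\overline\Q[U]^\times/\overline\Q^\times$. This is the lattice of divisors of degree zero supported on the three lines. Like the character lattice of $T$, it is free of rank one over $\Z[\sigma]/(1+\sigma+\sigma^2)$, so the torus is isomorphic to $T$.

Finally, $\pi_1(U(\CC))$ is generated by small loops around the three lines. Such a loop bounds a disc transversal to the line at a blown-up point, and the strict transform of this disc lies in $X(\CC)$.
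\end{proof}

\begin{remark}
Let $\cX$ be a model over $\Z$ of a variety as in Theorem~\ref{thmB}, with $\cX(\Z)\neq\emptyset$. Since $\Br X/\Br\Q$ is finite, $\cX(\Z)$ is dense in $\prod_{p>p_0}\cX(\Z_p)$ for some $p_0$. For example, take $\beta=-1$ and $k=0$ in Proposition~\ref{prop:norm}. For every integer $n\geq1$ with no small prime factor, each solution in $\OO_L$ of $\Nm(\xi)+\Tr(\xi)\equiv0\pmod n$ is congruent modulo $n$ to a solution of $\Nm(\xi)+\Tr(\xi)=0$.
\end{remark}

\end{document}
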